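\documentclass{amsart}
\usepackage{amsmath,amssymb}

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\title[Finite time breaking of gentle water waves]{Finite time breaking of\\ gentle water waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a hump of water, released from rest over a flat bed, develops a singularity in finite time under the full equations of irrotational gravity waves, in two and three dimensions, if it is high compared with the surrounding depth and long compared with its height. The initial slope may be arbitrarily small, the surface is allowed to overturn, and the shape of the hump may be taken from an open and dense set. For every shape, we prove steepening beyond any prescribed bound. The proof compares the action of fluid particles with the velocity potential on the bed, by means of two identities in a freely falling frame. We also give breaking criteria for periodic water waves and for the Whitham equation that involve only conserved quantities.
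\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

We consider the formation of singularities in the {\em water wave problem}
\begin{equation}\label{E:ww}
\begin{gathered}
\Delta\phi=0\ \text{ in }\Omega(t),\qquad \partial_y\phi=0\ \text{ on }\{y=0\},\\
p:=-\partial_t\phi-\tfrac12|\nabla\phi|^2-gy=0\ \text{ on }\Sigma(t),\qquad
\Sigma(t)\text{ moves with }\nabla\phi .
\end{gathered}
\end{equation}
Here $x\in\R^d$, $d=1$ or $2$, is the horizontal variable, $y$ is the height above the bed, and $g>0$ is the acceleration of gravity. The fluid occupies the region $\Omega(t)$ between the bed and the free surface $\Sigma(t)$. Its pressure is $p$, and its velocity is $v=\nabla\phi=(u,w)$, with $u$ horizontal and $w$ vertical.

For long waves, \eqref{E:ww} reduces to the shallow water equations
\begin{equation}\label{E:sw}
\partial_t\rho+\dv(\rho U)=0,\qquad \partial_tU+U\cdot\nabla U+g\nabla\rho=0,
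\end{equation}
whose solutions typically develop infinite slopes. This does not show that water waves break. The approximation is justified only while the solution of \eqref{E:sw} is smooth \cite{AL}. Dispersion takes effect as the front steepens, and in the Korteweg-de Vries equation it prevents singularities altogether. Both outcomes are seen in a channel, where weak bores are undular and strong bores break \cite[Chapter~13]{Whitham}.

Whitham proposed his nonlocal model (see \eqref{E:whitham}) to study this competition. Hur and Johnson \cite{HJ} showed that it also reproduces the other classical way in which a regular wave is destroyed, the Benjamin-Feir instability. Instabilities of wave trains have been established for \eqref{E:ww} itself \cite{BM,NS,BMV}, recently at arbitrary amplitude \cite{RSY}. Much less is known about breaking. Overturning waves were constructed in \cite{CCFGL}, and surfaces that touch themselves in \cite{CCFGG,CS}, by solving the equations for a short time near the final configuration. Coutand \cite{Coutand} obtained breakdown by integral identities for a two-fluid problem and for a falling rigid body. For the Whitham equation, the breaking theorems in \cite{Hur,SW} assume a steep initial slope; see \cite{BNR,CYY} for recent work. To our knowledge it has remained open whether a wave that starts with small slopes and small velocities ever becomes singular under \eqref{E:ww}. We shall show that it can, and that large height relative to the depth is what causes it.

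\

Let $h>0$ be the undisturbed depth. We call a solution {\em regular} on $[0,t_1]$ if the following hold.
\begin{itemize}
\item[(a)] $\overline{\Omega(t)}$ is the image of $\R^d\times[0,1]$ under an embedding, jointly $C^1$ in space and time, which maps $\R^d\times\{0\}$ onto the bed, $\R^d\times(0,1]$ into $\{y>0\}$, and $\R^d\times\{1\}$ onto $\Sigma(t)$. The potential $\phi$ is $C^2$ in space and time up to the boundary.
\item[(b)] Outside a bounded set, $\Omega(t)$ is the region under a graph. As $|x|\to\infty$, uniformly in $t$, the height of the graph tends to $h$, and $\phi+ght$ tends to zero with its first derivatives.
\item[(c)] The energy
\begin{equation}\label{def:E}
\E=\frac12\iint_{\Omega(t)}|v|^2+g\iint_{\Omega(t)\triangle\{0<y<h\}}|y-h|
\end{equation}
is finite and constant, where $\triangle$ denotes the symmetric difference.
\end{itemize}
The surface may overturn, and no quantitative bound on the solution is assumed. We release a hump of height $A$, length $L$ and shape $\eta\geq0$ from rest:
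\begin{equation}\label{E:data}
\Sigma(0)=\{y=h+A\eta(x/L)\},\qquad \phi|_{t=0}=0.
\end{equation}
If $\eta$ is a Schwartz function then a regular solution exists for a short time \cite{Lannes}. For $\eta\neq0$ with finite second moment and centroid $X_c$, we define the {\em shape index}
\begin{equation}\label{def:lambda}
\lambda(\eta)=c_d\frac{\big(\int\eta^2\big)\big(\int|X-X_c|^2\eta\big)^{d/2}}{\big(\int\eta\big)^{2+d/2}},
\qquad c_1=\frac{5\sqrt5}{3},\quad c_2=\frac{9\pi}{4}.
\end{equation}
It is unchanged by vertical and horizontal scaling. Its minimum value $1$ is attained at $(1-|X|^2)_+$.

\begin{theorem}[Singularity in finite time]\label{thm:main}
There is a relatively open and dense subset $\mathcal O$ of $\{\eta\in L^2(\R^d):\eta\geq0\}$ with the following property. For each Schwartz function $\eta\in\mathcal O$ there is $R>0$ such that if
\begin{equation}\label{E:regime}
A\geq Rh\quad\text{and}\quad L\geq RA,
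\end{equation}
then \eqref{E:ww}, \eqref{E:data} has no regular solution on $[0,RL/\sqrt{gA}]$. The set $\mathcal O$ contains
\begin{itemize}
\item[(i)] the positive part of every $r_0\in C_c^\infty(\R^d)$ that has a zero at which $\nabla r_0\neq0$;
\item[(ii)] every $\eta$ with $\lambda(\eta)\leq1.035$.
\end{itemize}
\end{theorem}

Condition (ii) holds for all small mollifications of $(1-|X|^2)_+^2$ and $(1-|X|)_+$, whose indices are less than $1.015$ in both dimensions.

The threshold for $A/h$ does not depend on $L$. One may therefore fix $A$ and $h$ and let $L\to\infty$. The initial elevation then tends to zero in $\dot H^s$ for every $s>d/2$, including the scaling critical index $1+d/2$, and all its derivatives tend to zero uniformly. Nevertheless each of these solutions becomes singular. For fixed $A/h$ they exist for a time comparable to $L/\sqrt{gA}$ by \cite{AL}, so the bound on the lifespan has the right order.

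A weaker conclusion holds without any condition on the shape.

\begin{theorem}[Steepening for every shape]\label{thm:steep}
For every nonzero Schwartz function $\eta\geq0$ and every $K\geq1$ there is $R>0$ such that, under \eqref{E:regime}, no regular solution of \eqref{E:ww}, \eqref{E:data} remains a graph of slope at most $K$ throughout $[0,RL/\sqrt{gA}]$.
\end{theorem}

The proofs are by contradiction. They give no value for $R$, and they do not decide whether the surface touches itself or loses smoothness in another way. The jets observed when a dam breaks over a wet bed \cite{SCB} suggest the former. We also do not know whether Theorem~\ref{thm:main} holds for every nonzero shape. The Gaussian in $d=1$, whose index is about $1.051$, narrowly fails (ii).

\

The obstruction to regularity is simple to describe. The pressure is nonnegative, so $\phi$ cannot increase on the bed. On the other hand, along a fluid particle $\phi$ changes at the rate $\frac12|v|^2-gy-p$. When $h\ll A$, the outer part of the hump becomes thin and fast, and it acquires a large positive potential. Such fluid cannot rest on the bed. We make this precise in Section~\ref{sec:potential} by weighting momentum and energy with a function of the potential. The pressure cancels from the first identity, and the second has a sign. Together they show that fluid with large potential is nearly in free fall, whatever the geometry of the surface. Since it cannot fall through the bed, there is very little of it. In Section~\ref{sec:breaking} we show that this is incompatible with the spreading of the hump.

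We have not seen these two identities elsewhere. The other tools are known. Positivity of the pressure is the argument of Wu \cite{Wu} for the Taylor sign condition. Virial identities for water waves appear in \cite{BO,AZ}, and Sideris \cite{Sideris} used the moment of inertia to prove the spreading of a fluid in vacuum. The relative energy method follows Dafermos \cite{Dafermos}, in a form for weak limits as in \cite{BDS}.

In Section~\ref{sec:extension} we treat periodic waves. We show that a periodic water wave with volume $M$, momentum $J$ and energy $\E$ becomes singular if $3|J|^2>4M\E$. We also show that a periodic solution of the Whitham equation blows up if its variance exceeds $1/4$, whatever its period or slope.

\subsection*{Notation}
From now on $g=1$. We write $e$ for the upward unit vector, $D_t=\partial_t+v\cdot\nabla$, and $\iint$ for the integral over $\Omega(t)$. Sets such as $\{\phi>c\}$ are subsets of $\Omega(t)$, and $|\cdot|$ denotes their volume. The flow of $v$ preserves volume, so a set of fluid particles has a volume independent of time.

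\section{The pressure and the potential}\label{sec:potential}

Throughout the section we consider a regular solution. The statements apply also to {\em periodic} regular solutions. For these, (b) is replaced by the requirement that $\Omega(t)$ and $\phi$ be periodic in $x$ with a compact period cell, $h$ is the mean depth, and integrals are taken over one period.

By the definitions of $p$ and $\E$,
\begin{gather}
D_tv=-\nabla p-e,\qquad D_t\phi=\tfrac12|v|^2-y-p,\label{E:material}\\
\iint\big(\tfrac12|v|^2+(y-h)_+\big)\leq\E.\label{E:energy}
\end{gather}
Let $b$ be a Lipschitz vector field, tangent to the bed, which vanishes in the fluid for large $|x|$ (or is periodic). Since $p=0$ on $\Sigma(t)$, the transport theorem gives
\begin{equation}\label{E:momentum}
\frac{d}{dt}\iint b\cdot v=\iint\big(v\cdot D_tb+p\dv b-b\cdot e\big).
\end{equation}

\begin{lemma}[Positivity]\label{L:pressure}
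The pressure is nonnegative. Consequently the trace $f$ of $\phi$ on the bed satisfies
\begin{equation}\label{E:bed}
\partial_tf+\tfrac12|\nabla f|^2=-p|_{y=0}\leq0.
\end{equation}
\end{lemma}

\begin{proof}
We have $\Delta p=-|\nabla^2\phi|^2\leq0$, and under (b) we have $p=h-y+o(1)$ as $|x|\to\infty$. If $p$ were negative somewhere, it would attain a negative minimum. This cannot occur on $\Sigma(t)$, nor in the interior by the strong minimum principle, nor on the bed, where $\partial_yp=-1$.
\end{proof}

\begin{lemma}[Few particles rise high]\label{L:high}
Let $Y\geq2h$ and $\Omega(0)\subset\{y\leq Y/2\}$. The particles that reach the height $Y$ during $[0,t]$ have volume at most $5\E tY^{-3/2}$.
\end{lemma}

\begin{proof}
Integrate $D_t(y-Y/2)_+^{3/2}\leq\frac32\big(\frac12w^2+(y-h)_+\big)$ along each such particle until it reaches $Y$, then integrate over these particles and use \eqref{E:energy}.
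\end{proof}

The next estimate is the main one. It uses no information about the shape of the surface.

\begin{proposition}[Free fall]\label{P:fall}
Let $\Phi\geq1$, $\Phi^{4/5}\geq4h$ and $\tau=\Phi^{1/5}$. Suppose that for some constants $c$ and $m$, throughout $[t_0,t_0+\tau]$,
\[
\phi\leq c\ \text{ on the bed}\quad\text{and}\quad|\{\phi>c+\Phi/3\}|\leq m.
\]
Then at the time $t_0+\tau$,
\[
|\{\phi\geq c+2\Phi\}|\leq18(\E+m)\Phi^{-1/5}.
\]
\end{proposition}

\begin{proof}
Let $s=t-t_0\in[0,\tau]$. The potential and the velocity in a freely falling frame are
\[
\psi=\phi-c+sy+\tfrac16s^3,\qquad\tilde v=\nabla\psi=v+se,\qquad\tilde w=w+s.
\]
By \eqref{E:material},
\[
D_t\psi=\tfrac12|\tilde v|^2-p,\qquad D_t\tilde v=-\nabla p,\qquad\dv\tilde v=0.
\]
Note that
\[
\{\psi>\Phi\}\subset\{\phi>c+\Phi/3\}\cup\{y>\Phi^{4/5}/2\}.
\]
Under (b) these sets are bounded, because the limit of $\phi$ at infinity is at most $c$. Let $N=\E+m$. By \eqref{E:energy} the last set has volume at most $4\E$. Since $\tau\geq1$, it follows that
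\begin{equation}\label{E:support}
|\{\psi>\Phi\}|\leq4N,\qquad\iint_{\psi>\Phi}|\tilde v|^2\leq4\E+8N\tau^2\leq12N\tau^2.
\end{equation}

Choose a smooth $\chi$ with $\chi=0$ on $(-\infty,\Phi]$, $\chi=1$ on $[2\Phi,\infty)$ and $0\leq\chi'\leq2/\Phi$. On the bed $\psi\leq\Phi/6$, so $\chi(\psi)p$ vanishes on the whole boundary. Integration by parts gives
\[
-\iint\chi(\psi)\partial_yp=\iint\chi'(\psi)p\tilde w,\qquad
-\iint\chi(\psi)\tilde v\cdot\nabla p=\iint\chi'(\psi)p|\tilde v|^2.
\]
Therefore
\begin{align}
\frac{d}{dt}\iint\chi(\psi)\tilde w&=\frac12\iint\chi'(\psi)|\tilde v|^2\tilde w,\label{E:first}\\
\frac{d}{dt}\iint\chi(\psi)\frac{|\tilde v|^2}{2}&=\iint\chi'(\psi)\Big(\frac14|\tilde v|^4+\frac12p|\tilde v|^2\Big).\label{E:second}
\end{align}
From \eqref{E:support}, \eqref{E:second}, $p\geq0$ and $\Phi=\tau^5$, we obtain
\[
\int_0^\tau\!\!\iint\chi'(\psi)|\tilde v|^4\leq24N\tau^2,\qquad
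\int_0^\tau\!\!\iint\chi'(\psi)|\tilde v|^2\leq24N\tau^{-2}.
\]
Hence $\int_0^\tau\!\iint\chi'(\psi)|\tilde v|^3\leq24N$ by the Cauchy-Schwarz inequality. Moreover $\iint\chi(\psi)|w|\leq(8N\E)^{1/2}\leq3N$ at each time. Since $\tilde w=w$ at $s=0$ and $\tilde w=w+\tau$ at $s=\tau$, integration of \eqref{E:first} yields
\[
\tau\iint\chi(\psi)\Big|_{s=\tau}\leq12N+6N.
\]
Finally, $\chi(\psi)=1$ wherever $\phi\geq c+2\Phi$.
\end{proof}

\section{Breaking vs. spreading}\label{sec:breaking}

We measure lengths in units of $A$ and time in units of $\sqrt{A/g}$, so that $A=g=1$. Throughout the section we suppose that there is a sequence of regular solutions on $[0,nL_n]$, with the data \eqref{E:data} for $(h,L,\eta)=(h_n,L_n,\eta_n)$, such that
\begin{equation}\label{E:sequence}
h_n\to0,\qquad L_n\to\infty,\qquad0\leq\eta_n\leq L_n^{1/2},\qquad\eta_n\to\rho_0\ \text{ in }L^2(\R^d).
\end{equation}
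We shall pass to the limit and find a contradiction.

\subsection*{Notation}
We often omit the index $n$. Let $(X,T)=(x,t)/L$, $Y=L^{5/6}$ and $E=\frac12\int\rho_0^2$. For a function $F$ on the fluid, its depth integral is
\[
[F](X,T)=\int_{\{y:(LX,y)\in\Omega(LT)\}}F(LX,y,LT)\,dy.
\]
We write $\mu_n$ for $L^{-d}$ times the volume measure on particles, and $X(T)$ for the scaled horizontal position of a particle. Thus $dX/dT=u$.

\subsection{The long wave limit}

Since $\E=\frac12L^d\int\eta_n^2$, \eqref{E:energy} reads
\begin{equation}\label{E:scaled}
\int\big[\tfrac12|v|^2+(y-h)_+\big]\,dX\leq E+o(1)
\end{equation}
uniformly in $T$. The solutions may oscillate violently, and a small amount of fluid may carry much of the energy to a great height. The limit must allow for both. Let
\[
G_n(T)=\int\big[\one_{y>Y}(\tfrac12w^2+y-Y)\big]\,dX.
\]

\begin{lemma}[Limiting balance laws]\label{L:limit}
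Along a subsequence, $G_n\to G$ weakly-$*$ in $L^\infty_{loc}$ and, as Radon measures on $\R^d\times[0,\infty)$,
\begin{gather*}
[1]\to\rho,\qquad[u]\to\rho U,\qquad[u\otimes u]\to\rho U\otimes U+B,\\
[\tfrac12w^2\one_{y<Y}]\to W,\quad[\min(y,Y)]\to V,\quad[p\one_{y<Y}]\to P,\quad[p\one_{y>Y}]\to Q.
\end{gather*}
Here $\rho,W,V,P,Q,G\geq0$, the matrix $B$ is positive semidefinite, and $[1](\cdot,T)\to\rho(\cdot,T)$ weakly in $L^2_{loc}$ for every $T$. In the weak sense, with the initial values $\rho=\rho_0$ and $\rho U=0$,
\begin{equation}\label{E:balance}
\partial_T\rho+\dv(\rho U)=0,\qquad\partial_T(\rho U)+\dv(\rho U\otimes U+B)+\nabla(P+Q)=0.
\end{equation}
Moreover
\begin{equation}\label{E:PV}
P=V-2W,\qquad V\geq\tfrac12\rho^2,
\end{equation}
and for almost every $T$,
\begin{gather}
\int_{\R^d}\big(\tfrac12\rho|U|^2+\tfrac12\tr B+W+V\big)+G(T)\leq E,\label{E:budget}\\
Q(\R^d\times[0,T])\leq TG(T)+2\int_0^TG.\label{E:Q}
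\end{gather}
\end{lemma}

In \eqref{E:budget} and below, $B,W,V,P$ are regarded as bounded functions of $T$ with values in the finite measures on $\R^d$. This is legitimate by \eqref{E:scaled} and \eqref{E:PV}.

\begin{proof}
Among vertical sections of given length, the integral of $(y-h)_+$ is least for the interval that starts at the bed. Hence $[(y-h)_+]\geq\frac12([1]-h)_+^2$, and $[1]$ is bounded in $L^2_{loc}$, uniformly in $T$. Together with \eqref{E:scaled}, this gives local bounds for all the quantities except the pressures. The matrix $[(1,u)\otimes(1,u)]$ is positive semidefinite, and so is its limit. Therefore the limit of $[u]$ has the form $\rho U$, and $B\geq0$.

The transport theorem gives $\partial_T[1]+\dv[u]=0$. This implies the first equation of \eqref{E:balance} and, by equicontinuity, the convergence at each $T$. Since
\[
\min(y,Y)+(y-Y)_+\leq h+(y-h)_+
\]
and $h[1]\to0$ locally, \eqref{E:budget} follows from \eqref{E:scaled}. For each continuous $r(X,T)\geq0$ of compact support and for large $n$, we have $[\min(y,Y)-r]\geq-r^2/2$. Thus $V\geq r\rho-r^2/2$ for all such $r$, whence $V\geq\rho^2/2$.

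Take $b=\theta(X,T)\min(y,Y)e$ in \eqref{E:momentum}, where $\theta\in C_c^\infty(\R^d\times[0,\infty))$. Integration in time gives
\[
\int\!\!\int\theta\big[(w^2+p)\one_{y<Y}-\min(y,Y)\big]
=-\frac1L\int\!\!\int\big[\min(y,Y)\,w\,(\partial_T\theta+u\cdot\nabla\theta)\big].
\]
The right side is $O(Y/L)$. Since $p\geq0$, this bounds $[p\one_{y<Y}]$ locally and proves $P=V-2W$.

Next take $b=(y-Y)_+e$. For large $n$ it vanishes in the fluid at $t=0$ and for large $|x|$. Hence
\[
\int_0^t\!\!\iint_{y>Y}p\leq\int_0^t\!\!\iint(y-Y)_++\iint_{\Omega(t)}(y-Y)_+w.
\]
Following particles and using Minkowski's inequality, we have
\[
\|(y-Y)_+\|_{L^2(\Omega(t))}\leq\int_0^t\|w\one_{y>Y}\|_{L^2(\Omega(t'))}\,dt'.
\]
In the scaled variables, therefore,
\[
\int_0^T\!\!\int[p\one_{y>Y}]\leq\int_0^TG_n+2\sqrt{G_n(T)}\int_0^T\!\sqrt{G_n}\leq TG_n(T)+2\int_0^TG_n.
\]
This bounds $[p\one_{y>Y}]$. Integrating against nonnegative functions of $T$ and passing to the limit, we obtain \eqref{E:Q}. Lastly, \eqref{E:momentum} with horizontal fields $b(X,T)$ gives the second equation of \eqref{E:balance}.
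\end{proof}

\subsection{The action of fluid particles}

A smooth solution of \eqref{E:sw} spreading over a dry bed satisfies all the relations of Lemma~\ref{L:limit}. Limits of regular water waves obey a further constraint.

\begin{lemma}[Action inequality]\label{L:action}
Let $T>0$, let $\Gamma\subset\R^d\times[0,T]$ be compact, and let $\PP_n$ be the set of particles with $(X(T'),T')\in\Gamma$ for all $0\leq T'\leq T$. Then
\[
\limsup_{n\to\infty}\int_{\PP_n}\frac{|X(T)-X(0)|^2}{2T}\,d\mu_n\leq(V+P)(\Gamma).
\]
\end{lemma}

\begin{proof}
Since $\phi=0$ initially, \eqref{E:bed} gives $\phi\leq0$ on the bed. Also $D_t\phi\leq\frac12|v|^2$, whence $\iint\phi_+\leq\E t$. Fix $\epsilon>0$. Proposition~\ref{P:fall} applies for large $n$ with
\[
c=0,\qquad\Phi=\epsilon L,\qquad m=3\E T/\epsilon,\qquad t_0+\tau=LT.
\]
It shows that the particles with $\phi\geq2\epsilon L$ at the time $LT$ have $\mu_n$-measure $O(L^{-1/5})$. By Lemma~\ref{L:high}, the particles that reach the height $Y$ by that time have $\mu_n$-measure $O(L^{-1/4})$. The integrand is bounded on $\PP_n$, so we may discard both sets.

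For each remaining particle, \eqref{E:material} gives
\[
\frac{|X(T)-X(0)|^2}{2T}\leq\int_0^T\tfrac12|v|^2\,dT'\leq2\epsilon+\int_0^T(y+p)\one_{y<Y}\,dT'.
\]
The integral of the right side over $\PP_n$ is at most
\[
2\epsilon\mu_n(\PP_n)+\int_\Gamma\big[\min(y,Y)+p\one_{y<Y}\big].
\]
Since $\mu_n(\PP_n)$ is bounded and $\Gamma$ is compact, it suffices to let $n\to\infty$ and then $\epsilon\to0$.
\end{proof}

We apply this first to the hump as a whole.

\begin{lemma}[Spreading]\label{L:spread}
Suppose that $\rho_0\neq0$ has finite second moment. Then $\int\rho$ is constant, and $a(T)=(\int|X|^2\rho)^{1/2}$ is finite, convex and nondecreasing. With $k=\frac12(a')^2$,
\begin{equation}\label{E:virial}
k+\int_{\R^d}(W+V)\leq E,\qquad aa''\geq\int_{\R^d}(\tr B+dP).
\end{equation}
Furthermore, if $k_\infty=\lim_{T\to\infty}k$, then
\begin{equation}\label{E:late}
\lim_{T\to\infty}\frac1T\int_0^T\!\!\int_{\R^d}(\tr B+P)=0,\qquad
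k_\infty\leq\liminf_{T\to\infty}\frac1T\int_0^T\!\!\int_{\R^d}V.
\end{equation}
\end{lemma}

\begin{proof}
Let $\theta(X)$ be Lipschitz with compact support. By \eqref{E:balance} and \eqref{E:budget}, $(\int\theta^2\rho)^{1/2}$ is Lipschitz in $T$ with the constant $\sqrt{2E}\|\nabla\theta\|_\infty$. Approximating $1$ and $|X|$ by such functions, we see that the mass is constant and $a$ is Lipschitz.

All the stresses in \eqref{E:balance} are finite measures on $\R^d\times[0,T]$. After a cutoff, we may therefore test the two equations with $|X|^2$ and $X$. For almost every $T$,
\[
aa'=\int\rho X\cdot U=\int_{\R^d\times[0,T]}\big(\rho|U|^2+\tr B+d(P+Q)\big).
\]
Hence $a'\geq0$, and $(a')^2\leq\int\rho|U|^2$ by the Cauchy-Schwarz inequality. This and \eqref{E:budget} prove \eqref{E:virial}, the second inequality in the sense of measures. Since $a''$ is a finite nonnegative measure on $[0,\infty)$ and $a=O(1+T)$, we have $\int_0^Taa''=o(T)$. The first part of \eqref{E:late} follows.

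Apply Lemma~\ref{L:action} with $\Gamma=\{|X|\leq\ell\}\times[0,T]$. Clearly
\[
\limsup_{n\to\infty}\int_{\PP_n}|X(0)|^2\,d\mu_n\leq a(0)^2.
\]
Let $\ell'<\ell$. A particle with $|X(T)|\leq\ell'$ that is not in $\PP_n$ has traveled at least $\ell-\ell'$. By \eqref{E:scaled}, such particles have measure at most $(2E+o(1))T^2/(\ell-\ell')^2$. We use the triangle inequality in $L^2(\PP_n,\mu_n)$ and let $n$, $\ell$, $\ell'$ tend to infinity, in this order, to find that
\[
\frac{(a(T)-a(0))^2}{2T}\leq\int_0^T\!\!\int_{\R^d}(V+P).
\]
The left side is $k_\infty T+o(T)$. This proves the second part of \eqref{E:late}.
\end{proof}

\subsection{Proof of the main results}

Let $\rho_0$ be as in (i) or (ii) of Theorem~\ref{thm:main}. We claim that the conclusion of the theorem holds for all nonnegative Schwartz functions in some $L^2$-neighborhood of $\rho_0$. The union of these neighborhoods is then the required set $\mathcal O$. It is dense because the functions in (i) are dense: to a nonnegative function in $C_c^\infty$ one may add a small function with disjoint support that changes sign transversally.

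If the claim fails, there are nonnegative Schwartz functions $\eta_n\to\rho_0$ for which no $R$ works. Taking $R=n+\|\eta_n\|_\infty^2$, we obtain a sequence as in \eqref{E:sequence}. It remains to exclude such a sequence.

\begin{proof}[Case \textup{(i)}]
Here $\rho_0=(r_0)_+$. After a translation, $r_0(0)=0$ and $\nu:=\nabla r_0(0)\neq0$. We shall show that the limit follows \eqref{E:sw} for a short time, and that the fluid near the origin then violates Lemma~\ref{L:action}.

Solving \eqref{E:sw} in powers of $T$, we find polynomials $r$ and $U^*$ in $T$, with coefficients in $C_c^\infty(\R^d)$, such that
\[
\partial_Tr+\dv(rU^*)=O(T^{10}),\qquad\partial_TU^*+U^*\cdot\nabla U^*+\nabla r=O(T^{10})
\]
for $0\leq T\leq1$, and
\begin{equation}\label{E:taylor}
r=r_0+\tfrac12T^2\dv(r_0\nabla r_0)+O(T^4),\qquad U^*=-T\nabla r_0+O(T^3).
\end{equation}
Note that $r$ changes sign. Define
\[
\HH(T)=E+\int\Big(\rho\big(\tfrac12|U^*|^2-U\cdot U^*-r\big)+\tfrac12r_+^2\Big)dX,
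\]
an expression that vanishes for the initial data, and let $V^*=V-\rho r+\frac12r_+^2$. By \eqref{E:PV} and \eqref{E:budget},
\begin{equation}\label{E:coercive}
\begin{gathered}
V^*\geq\big(V-\tfrac12\rho^2\big)+\tfrac12(\rho-r_+)^2\geq0,\\
\HH\geq\int\big(\tfrac12\rho|U-U^*|^2+\tfrac12\tr B+W+V^*\big)+G.
\end{gathered}
\end{equation}
We test the two equations of \eqref{E:balance} with $\frac12|U^*|^2-r$ and $-U^*$. Using $P=V-2W$ and
\[
\frac{d}{dT}\int\tfrac12r_+^2=-\int\tfrac12r_+^2\dv U^*+O(T^{10}),
\]
we obtain for almost every $T\leq1$ that
\begin{align*}
\HH(T)={}&-\int_0^T\!\!\int\big(\rho(U-U^*)\otimes(U-U^*)+B\big):\nabla U^*\\
&-\int_0^T\!\!\int(V^*-2W+Q)\dv U^*+O(T^{11}).
\end{align*}
By \eqref{E:Q} and \eqref{E:coercive}, $\HH(T)\leq CT\operatorname*{ess\,sup}_{[0,T]}\HH+CT^{11}$. Since $\HH$ is bounded, it follows that
\begin{equation}\label{E:small}
\HH(T)=O(T^{11})\quad\text{as }T\to0.
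\end{equation}

Fix $0<\beta\leq|\nu|/6$, let $T$ be small depending on $\beta$, and set
\[
\Gamma=\{(X,T'):0\leq T'\leq T,\ |X+\tfrac12T'^2\nu|\leq\beta T^2\}.
\]
The positive constants $c,C$ below are independent of $\beta$ and $T$. In $\Gamma$ the terms $\mp\frac12T'^2|\nu|^2$ in the expansion \eqref{E:taylor} of $r$ cancel, so that
\[
|r|\leq C\beta T^2,\qquad U^*=-T'\nu+O(T^3).
\]
Since $P\leq V\leq2V^*+r_+^2$, \eqref{E:coercive} and \eqref{E:small} give
\begin{equation}\label{E:upper}
(V+P)(\Gamma)\leq C\beta^{d+2}T^{2d+5}+CT^{12}.
\end{equation}

Consider the particles with $|X(0)|\leq\beta T^2/2$. Their measure converges to the integral of $\rho_0$ over this ball, which is at least $c(\beta T^2)^{d+1}$. If one of them leaves $\Gamma$ by the time $T$, then $\int|u-U^*|\,dT'\geq\beta T^2/4$ along its path up to the first exit. On the other hand,
\[
\limsup_{n\to\infty}\int_\Gamma\big[|u-U^*|^2\big]\leq2\int_0^T\HH\leq CT^{12}.
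\]
By the Cauchy-Schwarz and Chebyshev inequalities, those that leave have measure at most $C\beta^{-2}T^9+o(1)$. This is negligible compared with $(\beta T^2)^{d+1}$, because $d\leq2$. Those that stay satisfy
\[
|X(T)-X(0)|\geq\tfrac12|\nu|T^2-\tfrac32\beta T^2\geq\tfrac14|\nu|T^2.
\]
Lemma~\ref{L:action} therefore gives $(V+P)(\Gamma)\geq c\beta^{d+1}T^{2d+5}$. This contradicts \eqref{E:upper} if we choose first $\beta$ and then $T$ sufficiently small.
\end{proof}

\begin{proof}[Case \textup{(ii)}]
Place the centroid of $\rho_0$ at the origin and write $\lambda=\lambda(\rho_0)$. By \eqref{E:PV} and \eqref{E:virial},
\begin{equation}\label{E:Plower}
\int P=3\int V-2\int(W+V)\geq3\int V-2(E-k).
\end{equation}
Averaging in time and using \eqref{E:late}, we obtain $3k_\infty\leq2(E-k_\infty)$, that is,
\begin{equation}\label{E:twofifths}
k_\infty\leq\tfrac25E.
\end{equation}
We shall show that the hump spreads faster than this.

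At a fixed time, let $q=(\gamma_1-\gamma_2|X|^2)_+$ have the same mass and second moment as $\rho$. Then
\[
\int(\rho^2-q^2)\geq2\int q(\rho-q)\geq2\int(\gamma_1-\gamma_2|X|^2)(\rho-q)=0.
\]
Direct integration gives $\lambda(q)=1$. Consequently
\[
\int V\geq\frac12\int\rho^2\geq\frac{E}{\lambda z},\qquad\text{where}\quad z=\Big(\frac{a(T)}{a(0)}\Big)^d.
\]
By \eqref{E:virial} and \eqref{E:Plower},
\begin{equation}\label{E:ode}
aa''\geq d\Big(\frac{3E}{\lambda z}-2E+2k\Big).
\end{equation}
Since $\lambda<3/2$, $a$ is not constant. It is convex and nondecreasing, so $z$ takes every value in $[1,\infty)$. Multiply the absolutely continuous part of \eqref{E:ode} by $a'/a$. As the singular part of $k'$ is nonnegative, we find that
\[
k'\geq\frac{z'}{z}\Big(\frac{3E}{\lambda z}-2E+2k\Big)
\]
in the sense of measures. Equivalently, $z^{-2}\big(k-E+E/(\lambda z)\big)$ is nondecreasing. Its initial value is at least $-E(\lambda-1)/\lambda$. Hence
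\[
\frac{k_\infty}{E}\geq1-\frac1\lambda\Big(\frac1z+(\lambda-1)z^2\Big)\qquad\text{for every }z\geq1.
\]
For $z=12/5$ the right side decreases with $\lambda$, and at $\lambda=1.035$ it exceeds $0.402$. This contradicts \eqref{E:twofifths} and completes the proof of Theorem~\ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:steep}]
If the theorem fails, there is a sequence as in \eqref{E:sequence}, with $\eta_n=\rho_0=\eta$, whose surfaces are graphs $y=H(x,t)$ with $|\nabla H|\leq K$. Constants now depend on $K$. We claim that
\begin{equation}\label{E:korn}
W\leq C\tr B.
\end{equation}

At a fixed time, extend $u$ evenly and $w$ oddly across the bed. Then $\nabla_xw=\partial_yu$ and $\partial_yw=-\dv_xu$ in the doubled domain. For $x_0\in\R^d$ and $\ell=H(x_0)/(8K)$, let
\[
\mathcal D=\{|x-x_0|<\ell,\ |y|<H(x)\}.
\]
This cell is star-shaped with respect to every point of the ball of radius $\ell$ about $(x_0,0)$, its diameter is at most $C\ell$, and $w$ has mean zero on it. On such a domain, Bogovskii's lemma \cite[Lemma~III.3.1]{Galdi} provides $b=(b_1,b_2)\in H_0^1(\mathcal D;\R^d\times\R)$ with $\dv b=w$ and $\|\nabla b\|_{L^2}\leq C\|w\|_{L^2}$. For any constant vector $u_0$, two integrations by parts give
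\[
\iint_{\mathcal D}w^2=\iint_{\mathcal D}(u-u_0)\cdot(\partial_yb_1-\nabla_xb_2),
\quad\text{whence}\quad\iint_{\mathcal D}w^2\leq C\iint_{\mathcal D}|u-u_0|^2.
\]

By the Besicovitch theorem, the balls $\{|x-x_0|<\ell\}$ contain a cover of $\R^d$ with bounded overlap. The bound on the slope and \eqref{E:energy} give $(H-h)_+^{d+2}\leq CL^d$, so the radii are $o(L)$. Continuous functions of $(X,T)$ with compact support are therefore constant on each cell up to $o(1)$. Summing over the cells and passing to the limit, we obtain
\[
W\leq C\big(\rho|U-U^*|^2+\tr B\big)
\]
for every such field $U^*$. Approximating $U$ in $L^2_{loc}(\rho)$ proves \eqref{E:korn}.

Now $V=P+2W\leq C(\tr B+P)$. By \eqref{E:late}, $k_\infty=0$, so $a$ is constant. Then \eqref{E:virial} gives $\tr B=P=0$, and hence $V=0$. This is impossible, since $V\geq\rho^2/2$ and $\int\rho=\int\eta>0$.
\end{proof}

\section{Extensions}\label{sec:extension}

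For periodic waves, the results of Section~\ref{sec:potential} lead to a criterion with no small parameter. Let $\mathbb T$ be the horizontal period cell. The volume $M=h|\mathbb T|$, the momentum $J=\iint u$ and the energy \eqref{def:E} are conserved. Recall that $\phi$ is required to be periodic, which fixes the Galilean frame.

\begin{theorem}[Periodic water waves]\label{thm:periodic}
If $3|J|^2>4M\E$, then a periodic solution of \eqref{E:ww} cannot remain regular for all positive time.
\end{theorem}

\begin{proof}
Suppose that it does, and let $t\to\infty$. We have
\[
\frac{d}{dt}\iint w=\int_{\mathbb T}p|_{y=0}\,dx-M,
\]
and $\iint w$ is bounded. By \eqref{E:bed}, the mean of $f(\cdot,t)$ is at most $-ht+O(1)$. Along any path $\gamma$ on the bed, \eqref{E:bed} gives $\frac{d}{dt}f(\gamma,t)\leq\frac12|\gamma'|^2$. Therefore
\[
\max f(\cdot,t)\leq\min f(\cdot,t-1)+O(1)\leq-ht+O(1).
\]
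Apply Proposition~\ref{P:fall} on $[t-\tau,t]$ with $\Phi=t^{1/2}$ and $m=M$, and Lemma~\ref{L:high} with $Y=t^{5/6}$. We obtain a set $\PP$ of particles, of volume $M-o(1)$, which stay below $Y$ during $[0,t]$ and satisfy $\phi\leq-ht+o(t)$ at the time $t$.

By the Cauchy-Schwarz inequality, the momentum of $\PP$ is $J+o(1)$, uniformly on $[0,t]$. Its kinetic energy is thus at least $|J|^2/(2M)-o(1)$. Integrating the second equation of \eqref{E:material} over $\PP$ and $[0,t]$, we find that
\[
-Mht+o(t)\geq\frac{|J|^2}{2M}t-\int_0^t\!\!\iint_{y<Y}(y+p).
\]
With $b=\min(y,Y)e$, \eqref{E:momentum} gives $\int_0^t\!\iint_{y<Y}p\leq\int_0^t\!\iint y+O(Y)$. Moreover
\[
\iint y=\frac{Mh}{2}+\E-\frac12\iint|v|^2\leq\frac{Mh}{2}+\E-\frac{|J|^2}{2M}.
\]
Together these yield $3|J|^2\leq4M\E$.
\end{proof}

For example, let $d=1$, and let the initial surface be a smooth periodic graph $y=H(x)$ with $\langle H\rangle\langle1/H\rangle>3$, where the brackets denote means. The sinusoid $H=h(1+0.95\cos\kappa x)$ qualifies for every $\kappa$. Let $v_1$ be the $L^2(\Omega(0))$-projection of the horizontal unit vector onto gradients of periodic functions. It is divergence free and tangent to the bed. Testing against the gradient $(1-1/(\langle1/H\rangle H),0)$ gives
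\[
N:=\|v_1\|_{L^2}^2\geq M\Big(1-\frac{1}{\langle H\rangle\langle1/H\rangle}\Big)>\frac23M.
\]
For the initial velocity $\sigma v_1$ we have $J=\sigma N$ and $\E=\frac12\sigma^2N+\frac12\int(H-h)^2$. Theorem~\ref{thm:periodic} then applies as soon as $\sigma$ exceeds a threshold that does not depend on the wavelength.

\

Lastly, consider the Whitham equation, normalized as in \cite{HJ},
\begin{equation}\label{E:whitham}
\partial_tu+\M\partial_xu+\partial_x(u^2)=0,\qquad\widehat{\M u}(\xi)=\sqrt{\frac{\tanh\xi}{\xi}}\,\widehat u(\xi),
\end{equation}
where $u$ now denotes the surface elevation. The mean and the variance of a periodic solution are conserved. Here too a potential increases along particle paths, and the resulting threshold is explicit.

\begin{theorem}[The Whitham equation]\label{thm:whitham}
A smooth periodic solution of \eqref{E:whitham}, of any period, has a finite lifespan if
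\[
\sigma^2:=\langle u^2\rangle-\langle u\rangle^2>\tfrac14.
\]
\end{theorem}

\begin{proof}
By Galilean invariance we may assume that $\langle u\rangle=0$. Let $\N=\M^{-1}$. The function
\[
\xi\coth\xi=1+\sum_{j\geq1}\frac{2\xi^2}{\xi^2+j^2\pi^2}
\]
is a Bernstein function of $\xi^2$, and hence so is its square root. The latter equals $1$ at $\xi=0$ and is $o(\xi^2)$ at infinity. Its L\'evy-Khintchine representation \cite[Chapter~3]{SSV} therefore reads
\[
\N=1+\int_0^\infty\big(1-e^{s\partial_x^2}\big)\,\omega(ds)
\]
for a nonnegative measure $\omega$ with $\int\min(1,s)\,\omega(ds)<\infty$. By Jensen's inequality,
\[
\big(1-e^{s\partial_x^2}\big)(u^2)-2u\big(1-e^{s\partial_x^2}\big)u\leq-\big(e^{s\partial_x^2}u-u\big)^2\leq0.
\]
Hence $\N(u^2)\leq2u\N u-u^2$, a version of the inequality of C\'ordoba and C\'ordoba \cite{CC}.

Let $Z$ be the primitive of $\N u$ with mean zero. Integrating \eqref{E:whitham} in $x$ and applying $\N$, we obtain $\partial_tZ+u+\N(u^2)=\sigma^2$. Consequently
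\[
\partial_tZ+2u\partial_xZ\geq\sigma^2+u^2-u\geq\sigma^2-\tfrac14.
\]
Thus $\min Z(\cdot,t)\geq\min Z(\cdot,0)+(\sigma^2-\frac14)t$. But $Z$ has mean zero, so the lifespan is at most $|\min Z(\cdot,0)|/(\sigma^2-\frac14)$.
\end{proof}

By the usual energy estimate, a smooth solution of \eqref{E:whitham} continues as long as $\partial_xu$ remains bounded. In particular, the solution with the datum $A\cos\kappa x$ develops an unbounded slope in finite time for every $A>1/\sqrt2$ and every $\kappa>0$, however small.

\end{document}
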